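\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{enumerate,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cP{{\mathcal P}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\be{{\mathbf e}}
\newcommand\bh{{\mathbf h}}
\newcommand\bv{{\mathbf v}}
\newcommand\bD{{\mathbf D}}
\newcommand\one{{\mathbf 1}}
\newcommand\ve{\varepsilon}
\newcommand\loc{{\rm loc}}

\title[Ohm's law for the random Lorentz gas]{Non-perturbative approach to Ohm's law for the random Lorentz gas}
\author{Claude}
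\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the existence of a steady current, Ohm's law and the Einstein relation for a planar Lorentz gas with finite horizon in which the scatterers at different sites are independent and random.
\end{abstract}
\maketitle

\section{Introduction}

Random walks in evolving environments were first understood for almost constant transition probabilities (\cite{BMP,BZ,DKL}). Dolgopyat and Liverani \cite{DL} removed this restriction for a medium of independent Markov chains, by showing that the history recorded by the particle has a fading memory. Such walks are simplified versions of a question going back to Lorentz: do the laws of transport follow from the deterministic motion of a particle among random obstacles? In that problem both features that make the walks tractable are missing. The motion has no noise, and the medium is frozen, so it never forgets.

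For periodic obstacles, diffusion was proved in \cite{BS} and Ohm's law in \cite{CELS} (see also \cite{Ch}). For disordered obstacles there are results on ergodic properties (\cite{Le1,Le2,CL}), on simplified models (\cite{AL,DeL1,DK}) and on low density limits (\cite{LT}); the state of the problem is surveyed in \cite{DeL2}. Linear response in a frozen random medium is known for reversible stochastic dynamics (\cite{LR,GMP,GGN}). To our knowledge, not even the existence of a current has been established for a planar random Lorentz gas at fixed density. Here we prove that the current exists and obeys Ohm's law. Neither the disorder nor the density is assumed to be small.

We use the ensemble of \cite{Le2}. Let $\cA$ be a compact metric space, for instance a finite set. Each point of $\cA$ specifies a nonempty finite list of compact convex scatterers, whose boundaries are $C^3$ and have positive curvature. The length of the list is locally constant on $\cA$, and the boundaries vary continuously in the $C^3$ norm. A configuration $\omega\in\cA^{\bZ^d}$, with $d=2$, places at each site $y\in\bZ^2$ the list $\omega_y$ translated by $y$. We assume that, for every $\omega$, the scatterers are disjoint and every half-line meets the interior of one of them. The $\omega_y$ are independent and identically distributed, with joint law $\Pi$.

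The particle reflects elastically from the scatterers. Between collisions it is driven by a constant field $E\in\bR^2$ and by the Gaussian thermostat of \cite{CELS}:
\[
\dot q=v,\qquad \dot v=E-(E\cdot v)v,\qquad |v|=1 .
\]
Let $T$ be the collision map, acting on the space $M$ of outgoing collisions with the usual coordinates $(r,\varphi)$, and let $d\mu=\cos\varphi\,dr\,d\varphi$. For $x\in M$ let $X(x)\in\bZ^2$ be the site of the scatterer and $\tau(x)$ the time until the next collision. Put $M_y=\{X=y\}$, $X_n=X\circ T^n$ and $g=X_1-X_0$. For the gas without field, we write
\[
\langle F\rangle=\frac{\bE_\Pi\int_{M_0}F\,d\mu}{\bE_\Pi\,\mu(M_0)}
\]
for the equilibrium average.

\begin{theorem}\label{th-main}
For each random Lorentz gas as above there is $E_0>0$ such that the following holds.
\begin{enumerate}[(a)]
\item If $0<|E|\le E_0$, there is a nonrandom vector $J(E)$ such that
\[
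\lim_{t\to\infty}\frac{q(t)}t=J(E)
\]
for $\Pi$-almost every $\omega$ and Lebesgue almost every initial condition.

\item There is a symmetric positive definite matrix $\sigma$ such that
\[
J(E)=\sigma E+o(|E|)\qquad\text{as }E\to0 .
\]
That is, the current obeys Ohm's law.

\item The Einstein relation $\sigma=\bD/\langle\tau\rangle$ holds, where $\bD$ is the diffusion matrix of the gas without field:
\[
\begin{split}
\bD&=\lim_{n\to\infty}\frac1{2n}\big\langle (X_n-X_0)\otimes(X_n-X_0)\big\rangle\\
&=\lim_{z\uparrow1}\Big(\frac12\langle g\otimes g\rangle+\sum_{n\ge1}z^n\langle g\otimes g\circ T^n\rangle\Big).
\end{split}
\]
The existence of both limits is part of the statement.
\end{enumerate}
\end{theorem}

\begin{rem}
The proof takes from \cite{DL} the idea of using the history of the particle as the state of a Markov chain. Here the history is an unstable curve. Since the medium does not mix in time, the Ruelle--Perron--Frobenius theorem is replaced by a Poincar\'e inequality valid in every configuration (Proposition \ref{PrPoincare}). This makes available the resolvent method of \cite{KV} and the argument of Nash \cite{N}. Time reversal plays the role of reversibility, as it does for the persistent walks of \cite{To}. From \cite{LR,GMP} we take the idea of working at the length scale $1/|E|$, where the exponential weight of the invariant measure forces the particle forward.
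\end{rem}

\begin{rem}
We do not treat the fluctuations of $q(t)$ around $tJ(E)$, nor the regularity of $J$ away from $E=0$. The dimension two is used in Section \ref{ScPairs} and in Lemma \ref{lm-Nash}.
\end{rem}

\section{Standard pairs}\label{ScPairs}

This section recalls the facts about dispersing billiards that we need. Throughout, $|E|\le E_0$, and $E_0$ will be decreased finitely many times. The constants $C,c>0$ depend neither on $\omega$ nor on $E$.

By compactness, the curvatures and the free flights are bounded away from zero and infinity. Fix $R_0\geq 1$ such that $|g|\le R_0$ and such that the flights starting in $M_y$ are determined by the sites within distance $R_0$ of $y$. We write $y'\sim y$ if $|y'-y|\le R_0$.

The trajectories are the geodesics of the metric $e^{2E\cdot q}|dq|^2$, which is flat (\cite{DM,W}). Hence, up to a slowly varying change of scale, the system is locally an ordinary dispersing billiard. In particular $T$ preserves the measure $\mu_E=e^{E\cdot q}\mu$, and $\varphi\mapsto-\varphi$ conjugates $T$ to $T^{-1}$. Therefore
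\begin{equation}\label{EqSym}
\mu_E(M_y\cap T^{-n}M_{y'})=\mu_E(M_{y'}\cap T^{-n}M_y).
\end{equation}
We mostly use the locally normalized measure $\nu=e^{-E\cdot X}\mu_E=(1+O(|E|))\mu$. For a function $b$ on $\bZ^2$ let $\partial b=b(X_0)-e^{-E\cdot g}b(X_1)$. The invariance of $\mu_E$ and \eqref{EqSym} give
\begin{equation}\label{EqFlux}
\int (F\circ T-F)\,b(X)\,d\nu=\int\big(F\circ T-s(X_0,X_1)\big)\,\partial b\;d\nu
\end{equation}
for every symmetric function $s$, provided the integrals converge absolutely.

An \emph{unstable curve} is a graph $\varphi=\varphi(r)$ whose slope lies in a fixed invariant cone and which is contained in one homogeneity strip.\footnote{The strips are $\{(k+1)^{-2}<\pi/2-|\varphi|<k^{-2}\}$, $k\ge k_0$, together with the remaining central strip. See \cite[Chapter 5]{CM}.} Stable curves are defined symmetrically. By $W^u(x)$ and $W^s(x)$ we denote the maximal homogeneous unstable and stable manifolds. The distances from $x$ to their endpoints are $r^u(x)$ and $r^s(x)$.

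A \emph{standard pair} $\ell$ is an unstable curve with a probability density (\cite{CD}). We write $|\ell|$ for its length and $\bP_\ell,\bE_\ell$ for the associated probability and expectation. The singularities and the boundaries of the strips cut $T^n\ell$ into \emph{components}. Their preimages form a partition $\cF_n$ of $\ell$. Let $\ell_n(x)$ be the component containing $T^nx$, with the normalized image density, and let $r_n(x)$ be the distance from $T^nx$ to its endpoints. Then $(\ell_n)$ is a Markov chain with filtration $(\cF_n)$.

We admit only the pairs obtained, by restricting to subcurves and passing to components finitely many times, from one of the following: a straight unstable segment with the uniform density, or an unstable manifold with the conditional measure of $\mu_E$.

The next two propositions are proved in \cite[Chapters 4 and 5]{CM} for periodic tables. Their proofs are local and use only the bounds on the free flights, on the curvatures and on the derivatives of the curvatures. They therefore hold with uniform constants in our setting.\footnote{The uniformity of the constants is made explicit in \cite{SYZ,DZ}, the case of a small field is treated directly in \cite{Ch}, and the estimates are used for aperiodic gases in \cite{TZ,CL}.}

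\begin{proposition}[\bf Growth]\label{PrGrowth}
There are $\Lambda,\Lambda_1>1$ and $\theta<1$ with the following properties.
\begin{enumerate}[(a)]
\item Standard pairs have uniformly bounded curvature, and the logarithms of their densities are uniformly $\frac13$-H\"older. The map $T^n$ expands unstable curves, and $T^{-n}$ expands stable curves, by a factor at least $c\Lambda^n$.
\item {\rm(\cite[Theorem 5.52]{CM})} $\bP_\ell(r_n<\delta)\le C\delta\,(1+\theta^n/|\ell|)$.
\item $\sum_{I\in\cF_n}|I|^{3/4}\le C\Lambda_1^n$.\footnote{The image of an unstable curve has a bounded number of components in the $k$-th strip. They are expanded by a factor at least $ck^2$, and $\sum k^{-3/2}<\infty$.}
\item The unstable manifolds form a measurable partition of $M$, and the components of their images are again unstable manifolds with their conditional measures. Moreover {\rm(\cite[Theorem 5.17]{CM})} $\nu(x\in M_y:r^u(x)<\delta)\le C\delta$.
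\end{enumerate}
\end{proposition}

For $0<p<1$ it follows that
\begin{equation}\label{EqMoment}
\bE_\ell|\ell_n|^{-p}\le C_p\Big(1+\frac{\theta^n}{|\ell|}\Big)^p\le C_p'|\ell|^{-p},\qquad \int_{M_y}|W^u|^{-p}d\nu\le C_p .
\end{equation}
We use \eqref{EqMoment} constantly, often without mention.

\begin{proposition}[\bf Holonomy]\label{PrHol}
\begin{enumerate}[(a)]
\item {\rm(\cite[Section 5.12]{CM})} On a standard pair, $r^s\ge c\inf_{n\ge0}\Lambda^nr_n$.
\item {\rm(\cite[Section 5.8]{CM}, \cite[Lemma 11]{SYZ})} The holonomy $\bh$ along stable manifolds between two standard pairs is absolutely continuous. The logarithm of its Jacobian at $x$ is at most $C(|x-\bh x|^{1/3}+\vartheta)$ in modulus, where $\vartheta$ is the angle between the curves at $x$ and $\bh x$. If $x,x'$ lie in the same element of $\cF_n$, then so do $\bh x,\bh x'$ on the second pair, and the logarithms of the Jacobians at $x$ and $x'$ differ by at most $C\theta^n$.
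\end{enumerate}
\end{proposition}

\begin{proposition}[\bf Local ergodicity]\label{PrLoc}
{\rm(\cite[Section 4]{Le1}, \cite[Theorem 2.4]{Le2})}
Let $E=0$. If the restriction of a measurable function to a set of full measure is constant along stable and unstable manifolds,\footnote{Here the manifolds need not be homogeneous. Recurrence is not used in this part of \cite{Le1}.} then the function is almost everywhere constant on the phase space of each scatterer.
\end{proposition}

We call $U$ a \emph{future function} if it is Borel, constant on stable manifolds, and satisfies $|U|\le C_U(1+|X|)$. Functions of $(X_n)_{n\ge0}$ with this bound are examples. The flight time is not one, but Sinai's standard trick corrects it. Let $\pi x$ be the midpoint of $W^s(x)$, and set
\begin{equation}\label{EqTau}
\phi(x)=\sum_{n\ge0}\big(\tau(T^nx)-\tau(T^n\pi x)\big),\qquad \tilde\tau=\tau+\phi\circ T-\phi .
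\end{equation}
Then $\phi$ is uniformly bounded and $\tilde\tau$ is a future function. Note that $W^s(x)$ and $\tilde\tau(x)$ are determined by $x$ and by the sites within distance $R_0$ of the $X_n(x)$, $n\ge0$.

\section{A Poincar\'e inequality for the history of the particle}\label{ScPoincare}

We fix a small $\beta>0$ and then a small $\kappa>0$. The conditions they must satisfy appear in the proofs. For $F\ge0$ on $\bZ^2$ let $F^*_y=\sup_{y'}e^{-\kappa|y-y'|}F_{y'}$.

Given a function $U$ on $M$, let $V(x)=\bE_{W^u(x)}U$ be its conditional expectation given the past, and let $a_y=a_y(U)$ be its $\nu$-average over $M_y$. Define
\[
\begin{aligned}
A_y(U)&=\sup_{\ell\subset M_y}|\ell|^\beta|\bE_\ell U|, &\qquad D_y&=D_y(U)=\max_{y'\sim y}A_{y'}(U-a_y),\\
\cE_y&=\int_{M_y}(V\circ T-V)^2d\nu, & \Delta_y&=A_y(U\circ T-U)+\cE_y^{1/2}.
\end{aligned}
\]
Thus $D_y$ measures the local oscillation of $U$ as seen by standard pairs. Clearly $|a_y|\le CA_y(U)$, $A_y(U)\le C|a_y|+D_y$, and $|a_{y'}-a_y|\le CD_y$ for $y'\sim y$.

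\begin{proposition}\label{PrPoincare}
For every configuration and every future function, $D_y^*\le C\Delta^*_y$. Consequently
\begin{equation}\label{EqPoincare}
\sum_yw_yD_y^2\le C\sum_yw_y\big(\cE_y+A_y(U\circ T-U)^2\big)
\end{equation}
for every weight $w>0$ such that $\log w$ is $\kappa$-Lipschitz.
\end{proposition}

The second assertion follows from the first, since $(\Delta_y^*)^2\le\sum_{y'}e^{-2\kappa|y-y'|}\Delta_{y'}^2$. We prepare the proof with two lemmas, in which $U$ is a future function, $\delta$ is small and $\alpha=1/15$.

\begin{lemma}\label{lm-close}
\begin{enumerate}[(a)]
\item Let $\ell,\ell'$ lie in the same strip of $M_y$, have lengths comparable with $\delta$, and be at Hausdorff distance $O(\delta^2)$. Then $|\bE_\ell U-\bE_{\ell'}U|\le C\delta^\alpha D_y$.
\item If $\ell\subset M_y$ and $|\ell|\ge\delta$, there is a probability density $f_\ell$ on $(M_y,\nu)$, independent of $U$ and with Lipschitz norm at most $C_\delta$, such that $|\bE_\ell U-\int Uf_\ell\,d\nu|\le C\delta^\alpha D_y$.
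\end{enumerate}
\end{lemma}

\begin{proof}
The elements $I$ of $\cF_k$ carry standard pairs, so $|\bE_\ell(U-a_y|\cF_k)|\le D_y|I|^{-\beta}$ on $I$. Proposition \ref{PrGrowth}(c) gives $\bE_\ell|I|^{-1/4}\le C\Lambda_1^k/|\ell|$. By Jensen's inequality,
\begin{equation}\label{EqAtoms}
\big(\bE_\ell|I|^{-2\beta}\big)^{1/2}\le C\big(\Lambda_1^k/|\ell|\big)^{4\beta}.
\end{equation}
For a bounded $f$ on $\ell$ put $f_k=\bE_\ell(f|\cF_k)$ and $f_{-1}=0$. Expanding $f-f_{n-1}$ in martingale differences, we obtain
\begin{equation}\label{EqRough}
\big|\bE_\ell\big((f-f_{n-1})(U-a_y)\big)\big|\le CD_y|\ell|^{-4\beta}\sum_{k\ge n}\Lambda_1^{4\beta k}\|f-f_{k-1}\|_{L^2(\ell)} .
\end{equation}

(a) Let $\chi(s)=\min(1,(s-1)_+)$. On $\ell$ define
\[
\psi=\inf_{n\ge0}\chi\big(\delta^{-3/2}\Lambda^nr_n\big),
\]
and define $\psi'$ on $\ell'$ in the same way. If $\psi(x)>0$, then $W^s(x)$ crosses $\ell'$ by Proposition \ref{PrHol}(a), so $\bh x$ is defined. By Proposition \ref{PrGrowth}(b), $\bP_\ell(\psi<1)\le C\delta^{1/2}$. Restricting the infimum to $n\le k$ changes $\psi$ on a set of probability at most $C\Lambda^{-k}$. The resulting function varies by at most $C\delta^{-3/2}\Lambda^{-k}$ on each element of $\cF_{3k}$. The same holds for $\psi'$.

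Let $\cJ$ be the density of $\bh^{-1}_*\bP_{\ell'}$ with respect to $\bP_\ell$. The curvature bound implies that the angle between the curves is $O(\delta)$. Hence $\cJ=1+O(\delta^{1/3})$, and the variation of $\cJ$ on the elements of $\cF_k$ is exponentially small in $k$. Set
\[
f=1-\psi\,(\psi'\circ\bh)\,\cJ,\qquad f'=1-\psi'\,(\psi\circ\bh^{-1}),
\]
with $f=1$ where $\psi=0$ and $f'=1$ where $\psi'=0$. Since $U\circ\bh=U$,
\[
\bE_\ell U-\bE_{\ell'}U=\bE_\ell\big(f(U-a_y)\big)-\bE_{\ell'}\big(f'(U-a_y)\big).
\]
The holonomy respects the partitions $\cF_k$ and has bounded Jacobian. The above estimates therefore give, for some $\theta_1<1$ independent of $\beta$,
\[
\|f-f_{k-1}\|_{L^2(\ell)}\le C\min\big(\delta^{1/4},\delta^{-3/2}\theta_1^k\big)\le C\delta^{3/40}\theta_1^{k/10},
\]
and likewise for $f'$. For small $\beta$, the claim follows from \eqref{EqRough} with $n=0$.

(b) Cutting $\ell$ into pieces, we may assume $\delta\le|\ell|\le2\delta$. Take the chord of $\ell$ and shorten it by $\delta^2$ at both ends. Its translates by vectors of length at most $c\delta^2$ remain in the strip, and (a) applies to each of them. Averaging the translates against a smooth bump function produces $f_\ell$.
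\end{proof}

Let $\cP_m$ be the partition of the phase space of each scatterer into $4^m\times4^m$ equal boxes, in the coordinates given by normalized arclength and $\varphi$.

\begin{lemma}\label{lm-reg}
\begin{enumerate}[(a)]
\item For all $K,\eta>0$ there is $C_{K,\eta}$ with the following property. If the supremum of $|f|$ and its variation along each unstable manifold are at most $K$, then
\[
\Big|\int_{M_y}f(U-V)\,d\nu\Big|\le\eta D_y+C_{K,\eta}\Delta_y^* .
\]
\item For each large $m$ there is a $\cP_m$-measurable function $F_m$ such that
\[
\int_{M_y}|V-F_m|\,d\nu\le C2^{-\alpha m}D_y+C_m\Delta^*_y .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On an unstable manifold $W$ we have
\[
\bE_W\big(f(U-V)\big)=\bE_W\big((f-f_n)(U-a_y)\big)+\bE_W\big(f\,(\bE_W(U|\cF_n)-V)\big).
\]
Since $\|f-f_k\|_{L^2(W)}\le CK(\Lambda^{-k}/|W|)^{1/2}$, \eqref{EqRough} shows that the first term contributes at most $\eta D_y$ if $n$ is large. For the second term, write
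\[
\bE_W(U|\cF_n)-V=(V\circ T^n-V)-\sum_{k<n}\bE_W\big((U\circ T-U)\circ T^k\,\big|\,\cF_n\big).
\]
The first bracket has $L^1(M_y)$ norm at most $C_n\Delta_y^*$. On $I\in\cF_n$, the $k$-th summand is the average of $U\circ T-U$ over the standard pair $T^kI$, so it is at most $C_n\Delta^*_y|I|^{-\beta}$. By \eqref{EqAtoms} this also integrates to at most $C_n\Delta_y^*$.

(b) Let $\delta=2^{-m}$. Divide the boundary of each scatterer into $2^m$ equal arcs, and cut the unstable manifolds accordingly. Let $V_\delta(x)$ be the average of $U$ over the piece containing $x$. Applying (a) with $f=\operatorname{sign}(V_\delta-V)$, we get
\[
\int_{M_y}|V_\delta-V|\,d\nu\le\delta D_y+C_m\Delta^*_y .
\]
Let $G$ be the set of points of $M_y$ whose unstable manifold extends over their own arc and over the two adjacent arcs. Then $\nu(M_y\setminus G)\le C\delta$, so
\[
\int_{M_y\setminus G}|V-a_y|\,d\nu\le C\delta^{1/2}D_y .
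\]
Suppose that $x,x'\in G$ lie in the same box of $\cP_m$. Points of $G$ are at distance at least $c\delta$ from the boundaries of the strips, so $x$ and $x'$ lie in the same strip. Their unstable manifolds have bounded curvature, do not cross, and are $O(\delta^2)$ apart at one point of the middle arc. Hence they are $O(\delta^2)$ apart over that whole arc. Lemma \ref{lm-close}(a) gives $|V_\delta(x)-V_\delta(x')|\le C\delta^\alpha D_y$, and $|V_\delta-a_y|\le C\delta^{-\beta}D_y$ on $G$. On each box let $F_m$ be one of the values of $V_\delta$ on $G$, or $a_y$ if the box misses $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrPoincare}]
We first show that for each $\eta>0$ there is $C_\eta$ such that, for $|E|$ small enough,
\begin{equation}\label{EqComp}
\sum_{y'\sim y}\int_{M_{y'}}|V-a_y|\,d\nu\le\eta D^*_y+C_\eta\Delta_y^* .
\end{equation}
The left side is always at most $CD_y^*$. So if \eqref{EqComp} fails, we can translate and normalize to find $\omega_k$, $E_k\to0$ and $U_k$ such that $a_0=0$, $D_0^*=1$ and $\Delta_0^*\to0$, while the left side at $y=0$ is at least $\eta$. We may assume that $\omega_k\to\omega$, and we identify the phase spaces by normalized arclength.

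The functions $V_k$ are bounded in each $L^1(M_y)$, and by Lemma \ref{lm-reg}(b) they are precompact there. Let $V$ be a limit point. For each large $m$ there is a $\cP_m$-measurable $F_m$ such that
\[
\int_{M_y}|V-F_m|\,d\mu\le C2^{-\alpha m}e^{\kappa|y|}\qquad\text{for all }y .
\]
The collision maps converge almost everywhere to the map $T$ of $\omega$ without field, and their Jacobians with respect to $\mu$ are uniformly bounded above and below. Since $\cE_y\to0$ for each $y$, it follows that $V\circ T=V$.

We now run Hopf's argument. Take $m(n)=\lfloor\eta_0n\rfloor$, where $4^{\eta_0}<\Lambda^{1/4}$. The sets $T^{\pm n}M_y$ meet at most $Cn^2$ sites, all within distance $R_0n$ of $y$. If $\kappa$ is small, the Borel--Cantelli lemma shows that almost every $x$ has two properties:
\begin{itemize}
\item $(V-F_{m(n)})(T^{\pm n}x)\to0$;
\item for large $n$, the points $T^{\pm n}x$ are at distance more than $\Lambda^{-n/2}$ from the boundaries of the boxes of $\cP_{m(n)}$.
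\end{itemize}
If two such points lie on one stable manifold, their $n$-th images are eventually in a common box of $\cP_{m(n)}$. As $V$ is invariant, it takes the same value at both points. The same holds for unstable manifolds. By Proposition \ref{PrLoc}, $V$ is constant on each scatterer. Following a generic straight segment, we can join any two scatterers by a chain in which consecutive ones are linked by a set of flights of positive measure. Hence $V$ is constant, and $V=0$ because $a_0=0$. This contradiction proves \eqref{EqComp}.

Next let $\ell\subset M_{y'}$ with $y'\sim y$. If $|\ell|\ge\delta$, then Lemma \ref{lm-close}(b), Lemma \ref{lm-reg}(a) and \eqref{EqComp} give
\[
|\bE_\ell U-a_y|\le(C\delta^\alpha+C_\delta\eta)D^*_y+C_{\delta,\eta}\Delta_y^* .
\]
If $|\ell|<\delta$, choose $n$ with $\theta^n\asymp|\ell|$ and write
\[
\bE_\ell U-a_y=\bE_\ell\big(\bE_{\ell_n}U-a_y\big)-\sum_{k<n}\bE_\ell\,\bE_{\ell_k}(U\circ T-U).
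\]
We require $e^{\kappa R_0}\le\theta^{-\beta/4}$. By \eqref{EqMoment}, the right side is at most
\[
C(1+n)e^{\kappa R_0n}D_y^*+C\Delta^*_y\sum_{k<n}e^{\kappa R_0k}\theta^{\beta k}|\ell|^{-\beta}\le C|\ell|^{-\beta}\big(\delta^{\beta/2}D^*_y+\Delta_y^*\big)
\]
in modulus. Choosing first $\delta$ and then $\eta$, we obtain $D_y\le\frac12D_y^*+C\Delta_y^*$ for all $y$. Since $(F^*)^*=F^*$ and $D^*_y<\infty$, this implies $D_y^*\le2C\Delta_y^*$.
\end{proof}

\section{Resolvent estimates}\label{ScResolvent}

The estimates of this section also hold in every configuration. For $\lambda>0$ let
\[
R_\lambda f=\lambda\sum_{n\ge0}(1+\lambda)^{-n-1}f\circ T^n .
\]
This is the average of $f\circ T^t$ over a geometric time $t$ of mean $1/\lambda$. The function $U=R_\lambda f$ solves $U\circ T-U=\lambda(U-f)$. We identify a function $F$ on $\bZ^2$ with $F(X)$, and we set
\[
m_y(f)=\int_{M_y}f\,d\nu,\qquad [U]_w^2=\sum_yw_y\big(\lambda a_y^2+D_y^2\big).
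\]

\begin{lemma}\label{lm-energy}
There is $\lambda_0>0$ with the following property. Let $f$ be a future function, $0<\lambda\le\lambda_0$ and $U=R_\lambda f$. Let $\Gamma$ be the Lipschitz constant of $\log w_y-E\cdot y$. If $\Gamma$ is small enough and $\sum w\,(A(U)^2+A(f)^2)<\infty$, then
\begin{equation}\label{EqEnergy}
[U]_w^2\le C\lambda\Big|\sum w\,a\,m(f)\Big|+C\Gamma\sum w\,|a|D+C\lambda^2\sum w\,A(f)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{PrGrowth}(d), $U\circ T$ and $V\circ T$ have the same average on each unstable manifold. Multiply the equation for $U$ by $V w(X)$ and integrate. Using
\[
2V(V\circ T-V)=V^2\circ T-V^2-(V\circ T-V)^2,
\]
we get
\[
\lambda\int V^2w\,d\nu+\frac12\sum w\,\cE=\lambda\int fVw\,d\nu+\frac12\int(V^2\circ T-V^2)\,w\,d\nu .
\]
Apply \eqref{EqFlux} to the last integral, with $s(y,y')=(a_y^2+a_{y'}^2)/2$. For $x\in M_y$ we have $|\partial w|\le C\Gamma w_y$ and $|V(Tx)-a_y|\le D_y|W^u(Tx)|^{-\beta}$. So this integral is at most $C\Gamma\sum w\,D(|a|+D)$. Moreover
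\[
\Big|\int_{M_y}fV\,d\nu-a_ym_y(f)\Big|\le CA_y(f)D_y,\qquad\int_{M_y}V^2d\nu\ge ca_y^2 .
\]
Finally, \eqref{EqPoincare} gives
\[
\sum wD^2\le C\sum w\,\cE+C\lambda^2\sum w\big(a^2+D^2+A(f)^2\big).
\]
We combine these estimates and absorb the small terms in the left side.
\end{proof}

Fix $\ve>0$, small in terms of $\lambda_0$ and of the constants above. From now on constants may depend on $\ve$. Given a base point $y_0$, put
\[
\zeta_y=e^{-\ve\sqrt\lambda\,|y-y_0|},\qquad\lambda_E=(2|E|/\ve)^2 .
\]
Suppose $\lambda_E\le\lambda\le\lambda_0$ and $w=\zeta$ or $w=\zeta^2$. Then $\Gamma\le3\ve\sqrt\lambda$, so the middle term of \eqref{EqEnergy} can be absorbed:
\begin{equation}\label{EqEnergy2}
[U]_w^2\le C\lambda\Big|\sum w\,a\,m(f)\Big|+C\lambda^2\sum w\,A(f)^2 .
\end{equation}
Since $|m_y(f)|\le CA_y(f)$, this yields
\begin{equation}\label{EqEnergy3}
[R_\lambda f]_w^2\le C\lambda\sum w\,A(f)^2 .
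\end{equation}

\begin{lemma}\label{lm-Nash}
Let $0<\lambda\le\lambda_0$, $\lambda\ge\lambda_E$ and $\ell\subset M_{y_0}$. For $F\ge0$ on $\bZ^2$ and for bounded $U$ on $M$,
\begin{enumerate}[(a)]
\item $\bE_\ell R_\lambda F\le C|\ell|^{-2\beta}\big(\lambda\sum\zeta^2F^2\big)^{1/2}$;
\item $|\bE_\ell R_\lambda U|\le C|\ell|^{-2\beta}\big(\lambda\sum\zeta^2A(U)^4\big)^{1/4}\le C|\ell|^{-2\beta}[U]_\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider bounded $F$. Let $N(\lambda)$ be the best constant in (a) for a given $\lambda$. Since $|X_n-X_0|\le R_0n$ and $\ve$ is small, $N(\lambda)\le C$ for $\lambda_0/4\le\lambda\le\lambda_0$.

We have $|\bE_\ell R_\lambda U|\le\bE_\ell\big(A_{X_t}(U)|\ell_t|^{-\beta}\big)$. By the Cauchy--Schwarz inequality, the first inequality in (b) holds with the constant $CN(\lambda)^{1/2}$. Next apply Ladyzhenskaya's inequality on $\bZ^2$,
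\[
\sum b^4\le C\sum b^2\sum|\nabla b|^2,
\]
to $b=w^{1/2}a$, with $w=\zeta$ or $\zeta^2$. Together with $\sum w^2D^4\le(\sum wD^2)^2$, it gives
\begin{equation}\label{EqL4}
\lambda\sum w^2A(U)^4\le C[U]_w^4 .
\end{equation}
This proves the second inequality in (b).

It remains to bound $N(\lambda)$ for $\lambda<\lambda_0/4$. We use the identity
\[
R_\lambda=\tfrac14R_{4\lambda}+\tfrac34R_{4\lambda}R_\lambda
\]
and note that replacing $\lambda$ by $4\lambda$ squares $\zeta$. The first term contributes at most $\frac12N(4\lambda)$ to $N(\lambda)$. For the second, use the first inequality in (b) at $4\lambda$, and then \eqref{EqL4} and \eqref{EqEnergy3} with $w=\zeta^2$. The result is
\[
N(\lambda)\le\tfrac12N(4\lambda)+CN(4\lambda)^{1/2},
\]
so $N$ is bounded.
\end{proof}

From now on, unless stated otherwise, $E\ne0$ and
\[
\lambda=\lambda_E,\qquad R=R_\lambda,\qquad L=\lambda^{-1/2}=\frac{\ve}{2|E|},\qquad\be=\frac E{|E|}.
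\]

\begin{lemma}\label{lm-drift}
Let $\ell\subset M_{y_0}$ and $w_y=\exp\big(E\cdot(y-y_0)-\ve|E||y-y_0|\big)$.
\begin{enumerate}[(a)]
\item $\bP_\ell\big(E\cdot(X_n-X_0)\le s\big)\le C|E|^{-3}|\ell|^{-\beta}e^{s/2-c|E|^2n}$ for all $s\in\bR$.
\item For bounded $F\ge0$ on $\bZ^2$,
\[
\sum_{k\ge1}\bE_\ell R^kF=\lambda\sum_{n\ge0}\bE_\ell F(X_n)\le C|\ell|^{-2\beta}\Big(\lambda\sum wF^2\Big)^{1/2}.
\]
\item Let $x$ be distributed on $M_{y_0}$ according to normalized $\nu$. The probability that $\be\cdot(X_n-X_0)\le-KL$ for some $n$ is at most $Ce^{-cK}+o(1)$ as $E\to0$, uniformly in $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|f\|^2=\sum wA(f)^2$ and $G_s=\sum_{n\geq0}(1+s)^{-n-1}T^n$, where $T$ acts by composition. Consider $G_s$ on bounded nonnegative future functions. We claim that
\begin{equation}\label{EqGreen}
\|G_sf\|\le C|E|^{-2}\|f\|\qquad\text{for }-c|E|^2\le s\le\lambda_0 .
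\end{equation}
Along one of the four lattice directions, $w$ grows by a factor at least $e^{|E|/2}$ per step. Comparing $a$ with its translate in $\ell^2(w)$, we get the Hardy inequality
\[
|E|^2\sum wa^2\le C\sum wD^2 .
\]
Here $\Gamma=\ve|E|$, so the middle term of \eqref{EqEnergy} is again absorbed. For $s>0$, \eqref{EqEnergy} applied to $R_sf=sG_sf$ thus gives \eqref{EqGreen}, provided $\|G_sf\|$ is finite.

This is the case for $s=\lambda_0$, because $\|f\circ T^n\|\le C(1+n)e^{C|E|n}\|f\|$. The expansion $G_{s-s'}=\sum_{k\ge0}(s')^kG_s^{k+1}$ propagates finiteness downwards in steps $s'\le c|E|^2$. Hence \eqref{EqGreen} holds for all $s\in(0,\lambda_0]$, and one more step proves the claim.

Part (a) follows by applying $G_{-c|E|^2}$ to the indicator of $\{E\cdot(y-y_0)\le s\}$, whose norm is at most $C|E|^{-1}e^{s/2}$.

For (b), let $Y=\lambda G_sF$ with $0<s<\lambda$. Then $\|Y\|\le C\|F\|$. The resolvent identity gives $Y\le RF+RY$, and so $Y\le RF+R^2F+R^2Y$. Estimate the three terms by Lemma \ref{lm-Nash} and \eqref{EqEnergy3}, using $\zeta\le w$, and let $s\to0$.

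For (c), let $\varsigma$ be the first time at which $\be\cdot(X_n-X_0)\le-KL$. By (a), the growth estimate and the Cauchy--Schwarz inequality,
\[
\bP\big(\varsigma<\infty,\ |\ell_\varsigma|<e^{-\sqrt L}\big)\le Ce^{-\sqrt L/2}\sum_n\bP\big(\be\cdot(X_n-X_0)\le0\big)^{1/2}=o(1).
\]
If $|\ell_\varsigma|\ge e^{-\sqrt L}$, then $C\sqrt L$ steps later the component has length at least $c$ with probability at least $\frac12$. From such a component, Lemma \ref{lm-Nash}(a) shows that $|X_t-X_0|\le CL$ with probability at least $\frac12$. So the particle then spends an expected time at least $c/\lambda$ in the half-plane $\{\be\cdot(y-y_0)\le-(K-C)L\}$. By (b), the total expected time spent there is at most $Ce^{-cK}/\lambda$.
\end{proof}

\section{The environment as seen from the particle}\label{ScEnv}

Let $\bP$ be the annealed law: $\omega$ has law $\Pi$, and $x$ is distributed on $M_0$ according to normalized $\nu$. The chain $(\ell_n)$ starts from $\ell_0=W^u(x)$. Consider the sequence
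\[
Z=\big((g,\tilde\tau)\circ T^n\big)_{n\ge0}.
\]
Lemma \ref{lm-drift}(a) and the Borel--Cantelli lemma give
\begin{equation}\label{EqBall}
\liminf_{n\to\infty}\frac{\be\cdot X_n}n\ge c|E|\qquad\bP\text{-a.s.}
\end{equation}
Thus the particle keeps entering unexplored half-planes. This takes the place of mixing in time.\footnote{For stochastic walks, absolute continuity on half-spaces is a classical route to the law of large numbers; see \cite{RA}.}

\begin{lemma}\label{lm-ac}
The laws of $Z\circ T^n$, $n\ge0$, are uniformly absolutely continuous with respect to the law of $Z$. Moreover, the averages $\frac1n\sum_{k<n}(g,\tau)\circ T^k$ converge $\bP$-almost surely.
\end{lemma}

\begin{proof}
Here constants may depend on $E$. Let $S$ be a Borel set of sequences. By stationarity of $\Pi$ and invariance of $\mu_E$,
\[
\bP(Z\circ T^n\in S)\le C_n\bP(Z\in S).
\]
So it is enough to consider large $n$.

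Fix $\eta>0$. By Lemma \ref{lm-drift}(a) and the Markov property, we can choose $r$ and then $K$, independently of $n\geq K$, such that with probability at least $1-\eta$
\[
\inf_{j\ge n}\be\cdot X_j>\be\cdot X_n-r\quad\text{and}\quad\be\cdot X_n>\max_{j\le n-K}\be\cdot X_j+r+2R_0+1 .
\]
Let $s=\lceil\max_{j\le n-K}\be\cdot X_j\rceil+R_0$, and set
\[
S_s=\{x:\ Z(x)\in S,\ \be\cdot X_j(x)>s+R_0\text{ for all }j\ge0\}.
\]
Then $\bP(Z\circ T^n\in S)\le\eta+\bE\,\bP_{\ell_n}(S_s)$. For fixed $s$, the indicator of $S_s$ is a future function. Lemma \ref{lm-close}(b) therefore gives
\[
\bP_\ell(S_s)\le\eta|\ell|^{-\beta}+C_\eta\nu(S_s\cap M_y)\qquad\text{for }\ell\subset M_y .
\]
Hence
\[
\bP(Z\circ T^n\in S)\le C\eta+C_\eta\,\bE\sum_{|y-X_{n-K}|\le R_0K}\nu(S_s\cap M_y).
\]
The event that $(s,X_{n-K})$ takes a given value $(s_0,y_0)$ depends only on $x$ and on the sites with $\be\cdot y\le s_0$. The number $\nu(S_{s_0}\cap M_y)$ depends only on the other sites, and its mean is at most $C\bP(Z\in S)$. By independence,
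\[
\bP(Z\circ T^n\in S)\le C\eta+C_\eta K^2\,\bP(Z\in S),
\]
which proves the first assertion.

Now let $S$ be the set of sequences whose averages do not converge, and suppose that $\bP(Z\in S)>0$. Take the Ces\`aro means of the laws of $Z\circ T^n$ under $\bP(\,\cdot\,|Z\in S)$. They are uniformly absolutely continuous with respect to the law of $Z$. By the Dunford--Pettis theorem, a subsequence converges setwise. The limit is a shift invariant probability giving full mass to $S$, which contradicts Birkhoff's theorem. By \eqref{EqTau}, $\tilde\tau$ can be replaced by $\tau$.
\end{proof}

To show that the limit is not random, we need a weak Harnack inequality.

\begin{lemma}\label{lm-Harnack}
For all $K,\eta>0$ there is $\delta>0$ such that the following holds in every configuration if $|E|$ is small enough. Let $U$ be a $T$-invariant future function with values in $[0,1]$. If $\ell\subset M_{y_0}$, $|\ell|\ge|E|^2$ and $\bE_\ell U\le\delta$, then
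\[
L^{-2}\sum_{|y-y_0|\le KL}a_y(U)\le\eta .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $E\to0$ and $\delta\to0$. We omit its index. After $O(\log L)$ steps the component has length at least $c$ with probability at least $\frac12$, and one such component satisfies $\bE_{\ell_n}U\le2\delta$. Increasing $K$ by one, we may thus assume $|\ell|\ge c$ and $y_0=0$.

We view functions on $\bZ^2$ as functions of $y/L\in\bR^2$. For $F:\bZ^2\to[0,1]$ put $PF(y)=a_y(RF)$. By \eqref{EqEnergy3}, the functions $PF$ are bounded in $H^1_{\loc}(\bR^2)$ after interpolation. The same is true of $a=a(U)$, because $U=RU$. Passing to a subsequence, $a\to\bar a$ in $L^2_{\loc}$, and $\bar a$ is not zero.

Lemma \ref{lm-Nash}(b), applied to $U-a(X)$, bounds $|Pa-a|$ and $|\bE_\ell Ra-\bE_\ell U|$ by
\[
C\Big(\lambda\sum\zeta^2D^4\Big)^{1/4}\le C\lambda^{1/4}[U]_\zeta^{1/2}[U]_\zeta^{1/2}\Big/\max\big(1,[U]_\zeta\big)^{0}\le C\lambda^{1/4}.
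\]
So $Pa-a\to0$ uniformly, and $\bE_\ell Ra\to0$.

Let $\cZ=\{\bar a=0\}$, and choose functions $F:\bZ^2\to[0,1]$ converging to $\one_\cZ$ in $L^2_{\loc}$. For $s>0$,
\[
1-F\le a/s+(1-F-a/s)_+ ,
\]
and the last term converges in $L^2_{\loc}$ to a function bounded by $\one_{\{0<\bar a<s\}}$. Apply Lemma \ref{lm-Nash}(a) to that term, pass to the limit, and then let $s\to0$. We find
\[
\bE_\ell R(1-F)\to0,\qquad F\cdot P(1-F)\to0\quad\text{in }L^1_{\loc}.
\]
The first relation shows that $\cZ$ has positive measure, since otherwise Lemma \ref{lm-Nash}(a) would also give $\bE_\ell RF\to0$.

By \eqref{EqSym}, the kernel of $P$ is symmetric with respect to the weights $\mu_E(M_y)$. These are comparable with $1$ on bounded sets of the rescaled plane. The tails of the kernel are uniformly small by Lemma \ref{lm-Nash}(a). So the second relation implies $(1-F)\cdot PF\to0$ in $L^1_{\loc}$. Therefore
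\[
PF-F=(1-F)\,PF-F\,P(1-F)\to0,
\]
and $\one_\cZ\in H^1_{\loc}$. An indicator in $H^1_{\loc}(\bR^2)$ is constant, so $\bar a=0$ almost everywhere. This is a contradiction.
\end{proof}

\begin{lemma}\label{lm-01}
If $|E|$ is small enough, the limit in Lemma \ref{lm-ac} is almost surely equal to a constant $(\bv(E),\bar\tau(E))$.
\end{lemma}

\begin{proof}
Let $S$ be the event that the limit belongs to a given Borel set. Its indicator is an invariant future function. We show that $\bP(S)<1$ implies $\bP(S)<\frac12$. Applying this also to the complement of $S$ proves the lemma.

Let $K$ be a large constant. For $y_0\in\bZ^2$, let $\Xi(y_0)$ be the average, over the sites $y$ with $|y-y_0-2KL\be|\le L$, of
\[
\frac{\nu\big(x\in M_y\cap S:\ \be\cdot(X_j-y)>-KL\text{ for all }j\big)}{\nu(M_y)} .
\]
This variable depends only on the sites with $\be\cdot(y-y_0)>R_0$. By Lemma \ref{lm-drift}(c), its mean is at least $\bP(S)-\frac18$ if $K$ is large and $|E|$ is small. By Lemma \ref{lm-Harnack}, there is $\delta>0$ such that $\Xi(y_0)\le\frac18$ whenever some $\ell\subset M_{y_0}$ satisfies $|\ell|\ge|E|^2$ and $\bP_\ell(S)\le\delta$.

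Suppose $\bP(S)<1$. Choose an event $S'$ of positive probability, determined by finitely many of the variables $(g,\tau)\circ T^j$, such that $\bP(S|S')\le|E|^2$. Let $G_n$ be the event $\be\cdot X_n=\max_{j\le n}\be\cdot X_j$. We have three facts.
\begin{itemize}
\item By \eqref{EqBall}, $\bP(G_n|S')\ge c|E|$ for infinitely many $n$.
\item By the martingale convergence theorem, $\bP_{\ell_n}(S)\to\one_S$. Hence $\limsup_n\bP(\bP_{\ell_n}(S)>\delta\,|\,S')\le|E|^2$.
\item Approximating $S'$ by $\cF_k$-measurable events and using Proposition \ref{PrGrowth}(b), we get $\limsup_n\bP(|\ell_n|<|E|^2\,|\,S')\le C|E|^2$.
\end{itemize}
So there are arbitrarily large $n$ such that
\[
\bE\big(\Xi(X_n)\,\big|\,G_n\cap S'\big)\le\tfrac18+C|E| .
\]
For large $n$, the event $G_n\cap S'\cap\{X_n=y_0\}$ depends only on $x$ and on the sites with $\be\cdot(y-y_0)\le R_0$. It is therefore independent of $\Xi(y_0)$, and the left side is at least $\bP(S)-\frac18$. Thus $\bP(S)\le\frac14+C|E|<\frac12$.
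\end{proof}

\section{Proof of Theorem \ref{th-main}}

By stationarity, Lemmas \ref{lm-ac} and \ref{lm-01} apply to almost every initial collision in any $M_y$. Since $q-X$ is bounded at collisions, part (a) holds with
\begin{equation}\label{EqJ}
J(E)=\bv(E)/\bar\tau(E).
\end{equation}
It remains to find the asymptotics of $\bv(E)$ and $\bar\tau(E)$. We first bound time averages in the driven gas by spatial averages.

Tile $\bZ^2$ by squares $B$ of side $\lceil L\rceil$, and let $\hat B$ be the union of $B$ and its eight neighbors. For $b:\bZ^2\to\bR$ put
\[
|\nabla b|_y=\max_{y'\sim y}|b_{y'}-b_y|,\qquad\|b\|_L^2=\sum\big(|\nabla b|^2+\lambda b^2\big).
\]
Define
\[
\Theta_B(f)=\sup\Big\{\frac{|\sum_ym_y(f)b_y|}{L\|b\|_L}:\ b\ne0\text{ supported in }\hat B\Big\}.
\]
For such $b$ we have $\sum(|\nabla b|+|E||b|)\le CL\|b\|_L$.

\begin{lemma}\label{lm-time}
For each $\eta>0$ there is $p>0$, independent of $E$, with the following property. Let $f$ be a bounded future function with $A_y(f)\le\bar A$ for all $y$ and $\omega$. Assume that its Birkhoff averages converge $\bP$-almost surely to a constant $\bar f$. Assume also that $\Theta_B(f)\le\Theta'_B\le\Theta_{\max}$, where $\Theta'_B$ depends only on the sites within distance $5L$ of $B$, and $\Pi(\Theta_B'>\Theta_0)\le p$. Then
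\[
|\bar f|\le C|E|\,\big(\bar A+\Theta_0+\eta\,\Theta_{\max}\big).
\]
\end{lemma}

\begin{proof}
Let $U=Rf$. Split $\zeta a$ by a partition of unity subordinate to the squares $\hat B$, with gradients $O(1/L)$. This gives
\[
\Big|\sum\zeta\,a\,m(f)\Big|\le CL\Big(\sum_B\zeta_B\Theta_B^2\Big)^{1/2}[U]_\zeta,\qquad\zeta_B=\max_B\zeta .
\]
By \eqref{EqEnergy2} and Lemma \ref{lm-Nash}(b), for $\ell\subset M_{y_0}$,
\[
|\bE_\ell R^2f|\le C|\ell|^{-2\beta}|E|\Big(\bar A+\Big(\sum_B\zeta_B\Theta_B^2\Big)^{1/2}\Big).
\]
Call a square \emph{bad} if some square $B$ within distance $KL$ of it has $\Theta'_B>\Theta_0$. Fix $K=K(\eta)$ large. Then
\begin{equation}\label{EqGood}
|\bE_\ell R^2f|\le C|\ell|^{-2\beta}|E|\Big(\bar A+\Theta_0+\Theta_{\max}\big(\eta+\one_{\{y_0\text{ is in a bad square}\}}\big)\Big).
\end{equation}

Bad squares form a field with range of dependence $O(K)$ squares, and each square is bad with probability $O(K^2p)$. There are at most $C^N$ connected sets of $N$ squares containing the origin. So, if $p$ is small, then for almost every $\omega$ each such set contains at most $\eta^4N+C_\omega$ bad squares. Fix such an $\omega$. For the rest of the proof, expectations are taken at fixed $\omega$.

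Let $t_k$ be the sum of $k$ independent geometric times of mean $1/\lambda$, and let $N_B$ be the number of $k\le m$ with $X_{t_k}\in B$. By Lemma \ref{lm-Nash}(a), $\bE|X_{t_{k+1}}-X_{t_k}|\le CL$. The squares with $N_B>0$ therefore lie in a connected set containing the origin, of expected size at most $Cm$. The expected number of bad ones among them is at most $C\eta^4m+C_\omega$.

By Lemma \ref{lm-drift}(b), starting from $\ell$ in a square, the expected number of further sampled visits to that square is at most $C|\ell|^{-2\beta}$. Hence $\bE\sum_BN_B^2\le Cm$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{EqBad}
\limsup_{m\to\infty}\frac1m\sum_{k\le m}\bP(X_{t_k}\text{ is in a bad square})\le C\eta^2 .
\end{equation}
The multiplicities $\#\{k:t_k=n\}$, $n\ge0$, are i.i.d.\ and independent of the orbit. So $\frac1m\sum_{k\le m}f\circ T^{t_k}\to\bar f$ almost surely, and
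\[
\bar f=\lim_{m\to\infty}\frac1m\sum_{k\le m}\bE\,\bE_{\ell_{t_k}}R^2f .
\]
We conclude by \eqref{EqGood}, \eqref{EqBad} and one more application of the Cauchy--Schwarz inequality.
\end{proof}

We will use two simple facts. First, let $p_y$ be a bounded stationary field, independent of $E$. Then, as $L\to\infty$,
\begin{equation}\label{EqErg}
\sup_b\frac{|\sum p_yb_y|}{L^2\|b\|_L}\le C|\bE_\Pi p_0|+o(1)\qquad\text{in probability},
\end{equation}
where $b$ is supported in $\hat B$. To see this, cut $\hat B$ into squares of side $\eta L$ and replace $b$ by its average on each of them, at a cost $O(\eta\sup|p|)$. Then apply the ergodic theorem on each small square, and let $\eta\to0$.

Second, for fixed $n$, the first $n$ displacements and flight times converge in $L^1(M_y,\mu)$, as $E\to0$, to those of the gas without field. By compactness the convergence is uniform in $\omega$ and $y$.

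\begin{proof}[Proof of parts (b) and (c)]
\emph{The mean free time.} Take $f=\tilde\tau-\langle\tau\rangle$. By \eqref{EqTau} and \eqref{EqFlux},
\[
\Theta_B(f)\le\Theta_B':=\Theta_B(\tau-\langle\tau\rangle)+C\le CL .
\]
The field $m_y(\tau-\langle\tau\rangle)$ converges uniformly to its value at $E=0$, which is a centered stationary field. So $\Theta'_B/L\to0$ in probability by \eqref{EqErg}. Lemma \ref{lm-time} now gives
\begin{equation}\label{EqTime}
\bar\tau(E)\to\langle\tau\rangle\qquad\text{as }E\to0 .
\end{equation}

\emph{Approximate correctors.} Fix a unit vector $\xi$ and write $g_\xi=\xi\cdot g$. For $0<s\le\lambda_0$ and $z=(1+s)^{-1}$, define
\[
U_s=R_s(\xi\cdot X),\qquad u_s=U_s-\xi\cdot X=\sum_{n\ge0}z^{n+1}g_\xi\circ T^n,\qquad\psi_s=u_s\circ T+\tfrac12g_\xi .
\]
Then $U_s\circ T-U_s=su_s$ and $|su_s|\le R_0$. If $\lambda_E\le s$, Lemma \ref{lm-Nash}(a) gives $|\bE_\ell\,su_s|\le C\sqrt s\,|\ell|^{-2\beta}$. Taking the geometric mean of these two bounds, we get
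\begin{equation}\label{EqSmall}
A_y(su_s)\le Cs^{1/4}.
\end{equation}

For the moment let $E=0$. Define the antisymmetric stationary flux
\[
\Phi_s(y,y')=\int_{M_y\cap T^{-1}M_{y'}}\psi_s\,d\mu-\int_{M_{y'}\cap T^{-1}M_y}\psi_s\,d\mu .
\]
We have $\psi_s=U_s\circ T-\xi\cdot(X_0+X_1)/2$. By \eqref{EqSym}, we may replace $\psi_s$ in this formula by $U_s\circ T-a_y(U_s)$. The set $M_{y'}\cap TM_y$ is a union of unstable manifolds, so $|\Phi_s(y,y')|\le CD_y(U_s)$. Also
\[
\sum_{y'}\Phi_s(y,y')=m_y(su_s).
\]
Apply \eqref{EqEnergy3} with $\lambda=s$ to $\xi\cdot(X-y_0)$. It gives
\[
\sum\zeta D(U_s)^2\le C/s\le C\sum\zeta .
\]
By stationarity, $\Phi_s(0,\cdot)$ is therefore bounded in $L^2(\Pi)$, uniformly in $s$. By \eqref{EqSmall}, each weak limit $\Phi$ as $s\to0$ is divergence free.

Let $\bD_s=\frac12\langle g\otimes g\rangle+\sum_{n\ge1}z^n\langle g\otimes g\circ T^n\rangle$. Time reversal shows that $\bD_s$ is symmetric. Moreover
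\[
\bD_s\xi=\langle\psi_sg\rangle=\frac{\bE_\Pi\sum_y\Phi_s(0,y)\,y}{2\,\bE_\Pi\mu(M_0)} ,
\]
so $\bD_s$ is bounded. Let $\bD$ be any limit point of $\bD_s$ as $s\to0$. Choose a sequence $s_k\to0$ along which $\bD_{s_k}\to\bD$ and $\Phi_{s_k}$ converges weakly to some $\Phi$.

Fix $\eta>0$. By Mazur's lemma, a finite convex combination of $\Phi_{s_k}$ with arbitrarily large indices is within $\eta$ of $\Phi$ in $L^2(\Pi)$. Take the same combination of the $u_{s_k}$, and truncate the series far out. We obtain a function
\[
u=\sum_{n<N}c_n\,g_\xi\circ T^n
\]
with nonrandom coefficients. We use the same formula, with the same $c_n$, for $E\ne0$. Put $\psi=u\circ T+\frac12g_\xi$ and $h=g_\xi+u\circ T-u$. The indices and $N$ can be chosen so that:
\begin{enumerate}[(i)]
\item at $E=0$, the flux $\Phi_\psi$ of $\psi$ is within $C\eta$ of $\Phi$ in $L^2(\Pi)$;
\item at $E=0$, $|\langle\psi g\rangle-\bD\xi|\le C\eta$;
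\item for all small $|E|$, $A_y(h)\le C\eta$, by \eqref{EqSmall}.
\end{enumerate}
The constant $C$ does not depend on $\eta$ here or below.

\emph{The response to the field.} Let $f=h-E\cdot\bD\xi$. This is a bounded future function with Birkhoff average
\[
\bar f=\xi\cdot\bv(E)-E\cdot\bD\xi .
\]
Apply \eqref{EqFlux} with $F=\xi\cdot X+u$ and $s(y,y')=\xi\cdot(y+y')/2$. For $b$ supported in $\hat B$ it gives $\sum m_y(h)b_y=\int\psi\,\partial b\,d\nu$. On $M_y$,
\[
\partial b=-\big(b(X_1)-b(X_0)\big)+(E\cdot g)\,b_y+O\big(|E||\nabla b|_y+|E|^2|b_y|\big).
\]
Now let $E\to0$ with $\eta$ fixed, and replace the first $N+1$ displacements by those of the gas without field. We obtain
\[
\sum m_y(f)b_y=-\frac12\sum_{y,y'}\Phi_\psi(y,y')(b_{y'}-b_y)+\sum_y(E\cdot p_y)\,b_y+o(1)L\|b\|_L ,
\]
uniformly in $\omega$ and $b$. Here $p_y=\int_{M_y}(\psi g-\bD\xi)\,d\mu$ is computed at $E=0$.

Since $\Phi$ is divergence free, we may replace $\Phi_\psi$ by $\Phi_\psi-\Phi$ in the first sum. By (i) and the ergodic theorem, this sum is at most $C\eta L\|b\|_L$ for all $b$, with probability tending to one. By (ii) and \eqref{EqErg}, the same holds for the second sum. Therefore
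\[
\Pi\big(\Theta_B(f)>C\eta\big)\to0\qquad\text{as }E\to0 .
\]
The same formula shows that $\Theta_B(f)\le C_\eta$ always. For small $|E|$, the variable $\Theta_B(f)$ depends only on the sites within distance $5L$ of $B$. Apply Lemma \ref{lm-time}, with $\eta/C_\eta$ in place of $\eta$. Together with (iii), it gives
\[
\limsup_{E\to0}\frac{|\xi\cdot\bv(E)-E\cdot\bD\xi|}{|E|}\le C\eta .
\]
As $\eta$ and $\xi$ are arbitrary, $\bv(E)=\bD E+o(|E|)$.

This relation determines $\bD$. So $\bD_s$ has a single limit point, which is the second formula in (c). The matrix $\bD$ is symmetric, and it is positive definite by \eqref{EqBall}. In view of \eqref{EqJ} and \eqref{EqTime}, part (b) holds with $\sigma=\bD/\langle\tau\rangle$.

\emph{The mean square displacement.} Let $E=0$ and $d_n=\langle(\xi\cdot(X_n-X_0))^2\rangle^{1/2}$. The increments are stationary under $\langle\cdot\rangle$, so
\[
\sum_nd_n^2z^n=\frac{2z}{(1-z)^2}\,\xi\cdot\bD_s\xi .
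\]
Karamata's Tauberian theorem gives $\sum_{k\le n}d_k^2\sim n^2\,\xi\cdot\bD\xi$. Averaging the inequality $d_n\le d_k+d_{n-k}$ over $k$, we get $d_n^2\le Cn$. Hence $|d_{n+k}-d_n|\le d_k\le C\sqrt k$. Comparing the partial sums at $n$ and at $(1+\eta)n$, and letting $\eta\to0$, we conclude that $d_n^2\sim2n\,\xi\cdot\bD\xi$. This is the first formula in (c).
\end{proof}

\begin{thebibliography}{DeL2}
\bibitem[AL]{AL} R. Aimino, C. Liverani, \emph{Deterministic walks in random environment}, Ann. Probab. 48 (2020), 2212--2257.
\bibitem[BZ]{BZ} A. Bandyopadhyay, O. Zeitouni, \emph{Random walk in dynamic Markovian random environment}, ALEA 1 (2006), 205--224.
\bibitem[BMP]{BMP} C. Boldrighini, R. A. Minlos, A. Pellegrinotti, \emph{Almost-sure central limit theorem for a Markov model of random walk in dynamical random environment}, Probab. Theory Related Fields 109 (1997), 245--273.
\bibitem[BS]{BS} L. A. Bunimovich, Ya. G. Sinai, \emph{Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. 78 (1981), 479--497.
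\bibitem[CL]{CL} G. Canestrari, M. Lenci, \emph{K-mixing for aperiodic Lorentz gases}, arXiv:2607.24498.
\bibitem[Ch]{Ch} N. Chernov, \emph{Sinai billiards under small external forces I, II}, Ann. Henri Poincar\'e 2 (2001), 197--236; 9 (2008), 91--107.
\bibitem[CD]{CD} N. Chernov, D. Dolgopyat, \emph{Brownian Brownian motion I}, Mem. Amer. Math. Soc. 198 (2009), no. 927.
\bibitem[CELS]{CELS} N. Chernov, G. Eyink, J. Lebowitz, Ya. Sinai, \emph{Steady-state electrical conduction in the periodic Lorentz gas}, Comm. Math. Phys. 154 (1993), 569--601.
\bibitem[CM]{CM} N. Chernov, R. Markarian, \emph{Chaotic billiards}, Math. Surveys Monogr. 127, AMS, 2006.
\bibitem[DeL1]{DeL1} M. Demers, C. Liverani, \emph{Projective cones for sequential dispersing billiards}, Comm. Math. Phys. 401 (2023), 841--923.
\bibitem[DeL2]{DeL2} M. Demers, C. Liverani, \emph{Recent progress in the application of transfer operators to dispersing billiards}, arXiv:2606.10155.
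\bibitem[DZ]{DZ} M. Demers, H.-K. Zhang, \emph{A functional analytic approach to perturbations of the Lorentz gas}, Comm. Math. Phys. 324 (2013), 767--830.
\bibitem[DM]{DM} C. Dettmann, G. Morriss, \emph{Hamiltonian formulation of the Gaussian isokinetic thermostat}, Phys. Rev. E 54 (1996), 2495--2500.
\bibitem[DK]{DK} D. Dolgopyat, D. Karagulyan, \emph{Dynamical random walk on the integers with a drift}, arXiv:2008.03816.
\bibitem[DKL]{DKL} D. Dolgopyat, G. Keller, C. Liverani, \emph{Random walk in Markovian environment}, Ann. Probab. 36 (2008), 1676--1710.
\bibitem[DL]{DL} D. Dolgopyat, C. Liverani, \emph{Non-perturbative approach to random walk in Markovian environment}, arXiv:0806.3236.
\bibitem[GGN]{GGN} N. Gantert, X. Guo, J. Nagel, \emph{Einstein relation and steady states for the random conductance model}, Ann. Probab. 45 (2017), 2533--2567.
\bibitem[GMP]{GMP} N. Gantert, P. Mathieu, A. Piatnitski, \emph{Einstein relation for reversible diffusions in a random environment}, Comm. Pure Appl. Math. 65 (2012), 187--228.
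\bibitem[KV]{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986), 1--19.
\bibitem[LR]{LR} J. Lebowitz, H. Rost, \emph{The Einstein relation for the displacement of a test particle in a random environment}, Stochastic Process. Appl. 54 (1994), 183--196.
\bibitem[Le1]{Le1} M. Lenci, \emph{Aperiodic Lorentz gas: recurrence and ergodicity}, Ergodic Theory Dynam. Systems 23 (2003), 869--883.
\bibitem[Le2]{Le2} M. Lenci, \emph{Typicality of recurrence for Lorentz gases}, Ergodic Theory Dynam. Systems 26 (2006), 799--820.
\bibitem[LT]{LT} C. Lutsko, B. T\'oth, \emph{Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit}, Comm. Math. Phys. 379 (2020), 589--632.
\bibitem[N]{N} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.
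\bibitem[RA]{RA} F. Rassoul-Agha, \emph{The point of view of the particle on the law of large numbers for random walks in a mixing random environment}, Ann. Probab. 31 (2003), 1441--1463.
\bibitem[SYZ]{SYZ} M. Stenlund, L.-S. Young, H.-K. Zhang, \emph{Dispersing billiards with moving scatterers}, Comm. Math. Phys. 322 (2013), 909--955.
\bibitem[To]{To} B. T\'oth, \emph{Persistent random walks in random environment}, Probab. Theory Related Fields 71 (1986), 615--625.
\bibitem[TZ]{TZ} R. Trevi\~no, A. Zelerowicz, \emph{Statistical properties of Lorentz gases on aperiodic tilings, Part 1}, arXiv:2106.12550.
\bibitem[W]{W} M. Wojtkowski, \emph{W-flows on Weyl manifolds and Gaussian thermostats}, J. Math. Pures Appl. 79 (2000), 953--974.
\end{thebibliography}

\end{document}
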